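\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert#1\Vert}
\def\e{\mathrm e}
\def\im{\mathrm i}
\def\di{\,\mathrm d}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\ran{\operatorname{ran}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\cX{\mathcal X}
\def\bA{\mathbf A}
\def\bD{\mathbf D}
\def\vac{\mathsf v}
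\def\sP{\mathsf P}
\def\hL{\widehat L}

\begin{document}
\title[Diffusion in the Anderson model coupled to heat baths]{Diffusion in the Anderson model coupled to heat baths, at any disorder and any coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a particle on $\Z^d$ in a bounded ergodic potential, coupled at each site to a quantum heat bath. The dynamics is Hamiltonian, and no Markov or weak coupling approximation is made. For baths with an analytic form factor, we prove that the particle diffuses in every dimension, at every positive temperature, at every disorder strength and at every non-zero coupling. We obtain a central limit theorem and diffusive scaling for all position moments, with a non-random, positive definite diffusion matrix. In particular, the baths destroy Anderson localization.
\end{abstract}
\maketitle

\section{Introduction}
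A particle in a disordered solid at positive temperature is expected to move diffusively, even if the disorder localizes every eigenfunction of its Hamiltonian. The usual explanation \cite{Mott} is that the particle borrows energy from the lattice vibrations in order to hop between localized states. If each exchange erases the phase of the wave, the hops add up like the steps of a random walk. The mathematical difficulty is that nothing is really erased. The joint evolution is unitary, and the environment both remembers the particle and reacts on it.

One way forward is to remove the memory by hand. In the \emph{Markov-Anderson model} \cite{Pillet} the environment is a prescribed Markov process $\omega_t$ with a spectral gap, and
\begin{equation}\label{eq:MA}
\im\partial_t\psi_t(x)=K\psi_t(x)+v_x(\omega_t)\psi_t(x),
\end{equation}
with $K$ a hopping operator. Kang and Schenker \cite{KS} proved that $p_t(x)=\E|\psi_t(x)|^2$ satisfies
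\begin{equation}\label{eq:diffusion}
\sum_x\e^{\im\epsilon z\cdot x}p_{t/\epsilon^2}(x)\ \xrightarrow[]{\epsilon\to0}\ \e^{-\frac t2z\cdot\bD z}
\end{equation}
for real $z$, with $\bD>0$. Musselman and Schenker \cite{MS} extended this to complex $z$, and so obtained diffusive scaling for all moments. Schenker \cite{S} added a static ergodic potential to eq.~\eqref{eq:MA}. Fr\"ohlich and Schenker \cite{FS} proved diffusive scaling for a disordered Lindblad equation. In these works the environment is unaffected by the particle, and the invariant state has infinite temperature.

For Hamiltonian dynamics much less is known. De Roeck, Fr\"ohlich and Pizzo \cite{DFP} proved eq.~\eqref{eq:diffusion} for a particle weakly coupled to independent heat baths, and stated the expectation that diffusion persists at large coupling. A heavy particle weakly coupled to a single Bose field was treated in \cite{DF,DK}. These proofs are expansions around the kinetic limit, and they require translation invariance. For a particle in a disordered potential we know of no proof of diffusion in such a Hamiltonian model at fixed coupling, however small.

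In the present work we prove eq.~\eqref{eq:diffusion}, for complex $z$, for the Hamiltonian
\begin{equation}\label{eq:H}
H\psi(x)=K\psi(x)+\big[u_x+B+\lambda\phi_x(g)\big]\psi(x)
\end{equation}
where
\begin{enumerate}
\item $u$ is any bounded ergodic potential,
\item $B$ generates the free dynamics of independent Bose fields, one at each site, at any positive temperature, and
\item $\phi_x(g)$ is the field at $x$, and $\lambda$ is any non-zero real number.
\end{enumerate}
There is no small parameter. The main point is that the slow part of the dynamics is governed, exactly, by an operator in divergence form on $\Z^d$ which is \emph{elliptic, uniformly over all potentials of a given size}. Ellipticity replaces the spectral gap of \cite{KS,MS}, which is absent once there is disorder. We derive it from a Liouville theorem: a stationary state cannot radiate, and a state that does not radiate is in equilibrium.

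Several of the tools are borrowed. The form of the Liouvillean and its complex translation are due to Jak\v si\'c and Pillet \cite{JP}, and the equilibrium vector is Araki's (see \cite{DJP}). The use of the pull-through formula to gain compactness comes from the ground state problem \cite{G}. That bound states contain no asymptotic bosons is familiar from scattering theory \cite{DG}, and number bounds for eigenvectors at arbitrary coupling appear in \cite{M}. Schur complements were used for the disordered Markov model in \cite{S}. Our limits of cocycles follow an idea from \cite{Sh}, and the last step is the corrector method of \cite{PV}.

\section{Formulation of the results}
Let $\cF$ be the bosonic Fock space over $L^2(\R)\otimes\ell^2(\Z^d)$, with vacuum $\vac$ and number operator $N$. We write
$$a_\xi(f)=\int\overline{f(\omega)}a_\xi(\omega)\di\omega,\qquad \phi_\xi(f)=a_\xi^*(f)+a_\xi(f),\qquad B=\mathrm d\Gamma(\omega).$$
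The operator $H$ acts on $\ell^2(\Z^d;\cF)$. The frequency $\omega$ takes both signs because we use the Araki--Woods representation, in the form given in \cite{JP}. Thus $\vac$ represents the thermal state of the baths, and their correlation function is $\delta_{x,y}\int g(\omega)^2\e^{-\im t\omega}\di\omega$.

\subsection{Simple models}
In the following examples $K$ is the nearest neighbor hopping.
\begin{enumerate}
\item Let the $u_x$ be independent and uniform on $[-W,W]$, and let
$$g(\omega)=\omega^n\e^{-\omega^2}\sqrt{\omega/(1-\e^{-\beta\omega})},\qquad n=0,1,2,\ldots .$$
This is the Anderson model coupled to Ohmic ($n=0$) or super-Ohmic baths at inverse temperature $\beta$. For $\lambda=0$ and large $W$ it is localized \cite{AM}.
\item With the same baths, let $u$ be quasi-periodic, periodic or zero. The last case is the model of \cite{DFP}.
\item Let $\beta=0$ and $g(\omega)=(4\pi)^{-1/4}\e^{-\omega^2/8}$. The fields at different times then commute. We obtain eq.~\eqref{eq:MA} with the potential $u_x+\lambda V_x(t)$, where $V$ is Gaussian with covariance $\delta_{x,y}\e^{-(t-s)^2}$. The paths of $V$ are analytic, so it is not a function of a Markov process with a gap.
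\end{enumerate}

\subsection{Assumptions}
\begin{ass}[\emph{Hopping}]
$K\psi(x)=\sum_\zeta h(\zeta)\psi(x+\zeta)$, where $h$ is real and even and $h(0)=0$. The support $\Sigma$ of $h$ is finite and generates the group $\Z^d$.
\end{ass}
\begin{ass}[\emph{Potential}]\label{ass:u}
The law $\mu$ of $u$ is a shift invariant, ergodic probability measure on $\Omega=[-W,W]^{\Z^d}$, for some $W<\infty$.
\end{ass}
\begin{ass}[\emph{Baths}]\label{ass:g}
The form factor $g$ is real on $\R$ and satisfies
\begin{enumerate}
\item \emph{Detailed balance}: $g(-\omega)^2=\e^{-\beta\omega}g(\omega)^2$ for some $\beta\in[0,\infty)$.
\item \emph{Analyticity}: $g$ is analytic in a strip $|\Im\omega|<\theta_0$, and there $|g(\omega)|\le C_\kappa\e^{-\kappa|\omega|}$ for every $\kappa>0$.
\item \emph{Non-degeneracy}: $g(\omega)\ne0$ for real $\omega\ne0$.
\end{enumerate}
\end{ass}
Assumption \ref{ass:g} is somewhat stronger than the exponential decay of correlations required in \cite{DFP}.

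\subsection{Results}
Let $\psi_0\in\ell^2(\Z^d)$ be finitely supported. The position distribution and its \emph{characteristic function} (CF) are
$$p_t(x)=\big\Vert[\e^{-\im tH}(\psi_0\otimes\vac)](x)\big\Vert_{\cF}^2,\qquad M_t(z)=\sum_x\e^{\im z\cdot x}p_t(x).$$
Both depend on $u$. We will see in \S\ref{sec:analytic} that $H$ is essentially self-adjoint and that $M_t$ is entire.

\begin{thm}[Diffusive limit for the CF]\label{thm:CF}
Let $\lambda\ne0$. There is a non-random, positive definite matrix $\bD$ such that, for every finitely supported $\psi_0$ and every $t>0$,
$$\int_\Omega\Big|M_{t/\epsilon^2}(\epsilon z)-\norm{\psi_0}^2\e^{-\frac t2z\cdot\bD z}\Big|^2\di\mu\ \xrightarrow[]{\epsilon\to0}\ 0$$
uniformly for $z$ in compact subsets of $\C^d$. Furthermore $c\le\bD\le C$, where $c>0$ and $C<\infty$ depend only on $h,g,\beta,\lambda$ and $W$.
\end{thm}

\begin{cor}[Central limit theorem and all moments]\label{cor:CLT}
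Let $\gamma_{\bD}$ be the centered Gaussian measure with covariance $\bD$. If $f$ is continuous and polynomially bounded, then
$$\sum_xf(x/\sqrt t)\,p_t(x)\ \xrightarrow[]{t\to\infty}\ \norm{\psi_0}^2\int f\di\gamma_{\bD}\qquad\text{in }L^2(\mu).$$
In particular, $t^{-q/2}\sum_x|x|^qp_t(x)$ has a finite, positive, non-random limit for every $q>0$ and $\psi_0\neq0$.
\end{cor}
\begin{proof}
For trigonometric polynomials this is Theorem \ref{thm:CF} with real $z$. With imaginary $z$, the theorem shows that $\sum_x\e^{|x|/\sqrt t}p_t(x)$ is bounded in $L^2(\mu)$ as $t\to\infty$. Given $\delta>0$, there is a trigonometric polynomial $f_1$ with $|f-f_1|\le\delta\e^{|x|}$ everywhere: cut $f$ off outside a large cube, extend it periodically, and approximate uniformly. The claim follows.
\end{proof}

The proof also shows that no bounded potential, random or not, can trap the particle.
\begin{thm}[Occupation times]\label{thm:green}
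Let $\lambda\ne0$ and let $\psi_0$ be finitely supported. There is $C<\infty$ such that, for every $u\in\Omega$, $x\in\Z^d$ and $0<\eta\le1$,
$$\int_0^\infty\e^{-\eta t}p_t(x)\di t\ \le\ C\int_{[-\pi,\pi]^d}\frac{\di k}{\eta+|k|^2}.$$
\end{thm}
\begin{rems*}
1) The right hand side is of the same order as for the simple random walk. For $d\ge3$ it is bounded, so the particle is transient. 2) The constants come from compactness arguments. We obtain no information about their dependence on $\lambda$ or $\beta$, and none about the case $\lambda=0$. 3) We do not prove almost sure convergence in Theorem \ref{thm:CF}.
\end{rems*}

\subsection{Organization}
\begin{itemize}
\item[\S\ref{sec:analytic}] The evolution is defined for complex times.
\item[\S\ref{sec:FKP}] The CF is expressed through a damped semigroup.
\item[\S\ref{sec:spectral}] We state the three basic lemmas on the generator, and reduce its resolvent to an elliptic operator.
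\item[\S\ref{sec:proof}] Theorems \ref{thm:CF} and \ref{thm:green} are proved.
\item[\S\ref{sec:liouville}] The Liouville theorem is proved.
\item[\S\ref{sec:uniform}] The uniform resolvent bounds and ellipticity are proved.
\item[\S\ref{sec:dyson}] The Dyson series is estimated.
\end{itemize}

\subsection*{A word on notation}
We absorb $\lambda$ into $g$. Constants may depend on $h,g,\beta,W$, and on $\psi_0$ where it occurs, but never on the potential or on the ``medium'' introduced in \S\ref{sec:media}. Inner products are linear in the second argument, and $\norm\psi_\pm=\norm{(N+1)^{\pm1/2}\psi}$. We write $P_\xi$ for the projection onto the site $\xi$, and $\sigma_\zeta$ for the shift of $\cF$, so that $\sigma_\zeta a_\xi\sigma_\zeta^{-1}=a_{\xi+\zeta}$.

\section{Complex times and analyticity for the CF}\label{sec:analytic}
Let $\cM$ be a separable Hilbert space and $\cE=\cM\otimes\cF$. For $\Psi:\Z^n\to\cE$ and $\kappa\in\R$, put
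$$\norm\Psi_{(\kappa)}^2=\sum_x\e^{2\kappa|x|}\big\Vert\Gamma(\e^{\kappa(1+|\omega|)})\Psi(x)\big\Vert^2 .$$
Let $\cD$ be the space of $\Psi$ for which all these norms are finite. Its dual $\cD'$ consists of the $\Psi$ for which at least one is finite.

The generators below have the form $Y=Y_0+I$, where $Y_0=B+\vartheta N$ with $\vartheta\in\C$, and $I$ is a finite sum of terms of two kinds. A term of the first kind is a fixed shift of $x$, composed with some $\sigma_\zeta$ and with a bounded family of operators on $\cM$ indexed by $x$. A term of the second kind is $a_\xi(f)$ or $a^*_\xi(f)$, where $\xi$ may depend on $x$, and $\e^{\kappa|\omega|}f\in L^2$ for all $\kappa$.

\begin{lem}[Dyson series]\label{lem:dyson}
Let $I(s)=\e^{sY_0}I\e^{-sY_0}$ and
$$U_n(s)=s^n\int_{0\le t_1\le\dots\le t_n\le1}I(st_1)\cdots I(st_n)\di t .$$
Then $\norm{U_n(s)\Psi}_{(\kappa)}\le C_\kappa^n(n!)^{-1/2}\norm\Psi_{(\kappa+1)}$, locally uniformly in $s\in\C$. The operators $\e^{sY}=\sum_nU_n(s)\e^{sY_0}$ form a group of continuous maps of $\cD$, and $\e^{sY}\Psi=\sum_ns^nY^n\Psi/n!$ for $\Psi\in\cD$. If $Y$ is symmetric, then it is essentially self-adjoint on $\cD$ and this group agrees with the one given by the functional calculus.
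\end{lem}
The proof is in Appendix \ref{sec:dyson}. By duality the group also acts on $\cD'$. With $Y=H$ we find that $\e^{-\im tH}(\psi_0\otimes\vac)$ lies in $\cD$ and depends continuously on $u$. Hence $M_t$ is entire.

\section{A Feynman-Kac-Pillet formula}\label{sec:FKP}
\subsection{The Liouvillean}
For the moment fix $u\in\Omega$ and take $\cM=\C$. A \emph{kernel} is an element $\Psi(x,y)$ of $\cD'$ over $\Z^d\times\Z^d$. Let $\cK$ be the Hilbert space of square summable kernels. For a finite range operator $A$ on $\ell^2(\Z^d)$, we write $A^L$ and $A^R$ for left and right matrix multiplication by $A$. With $\tilde g(\omega)=\e^{-\beta\omega/2}g(\omega)$, define
$$V_L=K^L+u_x+\phi_x(g),\qquad V_R=K^R+u_y+\phi_y(\tilde g),\qquad L=B+V_L-V_R,$$
$$U_L(s)=\e^{s(B+V_L)}\e^{-sB},\qquad U_R(s)=\e^{s(B-V_R)}\e^{-sB},\qquad U=U_R(\beta/2).$$
The role of $\e^{-\beta H/2}$ is played by the kernel
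$$\varrho=U\varrho_0,\qquad\varrho_0(x,y)=\delta_{x,y}\vac .$$

\begin{lem}\label{lem:algebra}
\begin{enumerate}
\item The operators $U_L(s)$ and $A^L$ commute with $U_R(s')$ and $A'^R$, and $\e^{sL}=U_L(s)U_R(s)\e^{sB}$.
\item $L\varrho=0$.
\item $p_t(w)=\ip{\Xi}{\e^{\im tL}P_w^L\varrho}$, where $\Xi=U_R(-\beta/2)(\psi_0\otimes\overline{\psi_0}\otimes\vac)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $V_L(s)=\e^{sB}V_L\e^{-sB}$, and define $V_R(s)$ likewise. By detailed balance $g\tilde g$ is even, so
$$[V_L(s),V_R(s')]=\delta_{x,y}\int g\tilde g\,\big(\e^{(s'-s)\omega}-\e^{(s-s')\omega}\big)\di\omega=0 .$$
The commutation relations follow term by term in the Dyson series. Both sides of the formula for $\e^{sL}$ solve $X'=XL$ with $X(0)=1$.

(2) Let $H'=B-V_R$, so that $\varrho=\e^{\beta H'/2}\varrho_0$ and $L=H'+V_L$. Since $V_L$ commutes with $U$, we have $V_L\e^{\beta H'/2}=\e^{\beta H'/2}V_L(-\beta/2)$. By inspection $V_L(-\beta/2)\varrho_0=V_R\varrho_0=-H'\varrho_0$. Hence $L\varrho=0$.

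(3) Let $X=U_L(\im t)P_w^LU_L(\im t)^{-1}$. This is $\e^{\im tH}P_w\e^{-\im tH}$ acting in the variable $x$. By (1) and (2), $\e^{\im tL}P_w^L\varrho=X\varrho=UX\varrho_0$. Since $U_R(-\beta/2)=(U^*)^{-1}$, the inner product equals $\ip{\psi_0\otimes\overline{\psi_0}\otimes\vac}{X\varrho_0}=p_t(w)$.
\end{proof}

The row $\varrho(x,\cdot)=U(\delta_x\otimes\vac)$ is real, non-zero and continuous in $u$. The $n$th term of its Dyson series has norm at most $C^n(n!)^{-1/2}$ and contains at most $n$ bosons. In that term, $y$ and all the bosons are within distance $Cn$ of $x$.

\subsection{The augmented space}\label{sec:media}
A \emph{medium} is a separable Hilbert space $\cM$ with a unitary representation $\tau$ of $\Z^d$ and commuting self-adjoint operators $u_x$, such that
$$\norm{u_x}\le W,\qquad\tau_\zeta u_x\tau_\zeta^{-1}=u_{x+\zeta}.$$
The main example is $L^2(\mu)$ with the shifts and the coordinate functions, but we need estimates that are uniform over all media. By the functional calculus, a continuous function $f$ from $\Omega$ to a Hilbert space $\cH_0$ defines a map $\cM\to\cM\otimes\cH_0$ of norm at most $\sup\norm f$. In this way $L$ and $U$ act on $\cE$-valued kernels, $\varrho(x,y)$ maps $\cM$ to $\cE$, and Lemma \ref{lem:algebra} remains valid. With $T_\zeta=\tau_\zeta\otimes\sigma_\zeta$, we have $T_\zeta\varrho(x,y)=\varrho(x+\zeta,y+\zeta)\tau_\zeta$.

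The augmented space is $\cH=\ell^2(\Z^d;\cE)$. For $k\in\C^d$, the \emph{$k$-extension} of $\psi\in\cH$ is the kernel
$$\Psi(x,y)=\e^{\im k\cdot x}T_x\psi(y-x).$$
On such kernels $L$ acts as
\begin{multline*}
\hL_k\psi(y)=\sum_\zeta h(\zeta)\big[\e^{\im k\cdot\zeta}T_\zeta-1\big]\psi(y-\zeta)\\
+\big[u_0-u_y+B+\phi_0(g)-\phi_y(\tilde g)\big]\psi(y).
\end{multline*}
We omit the subscript, and speak simply of the extension, when $k=0$. For real $k$, the operator $\hL_k$ is the operator $\hL$ of another medium, in which $\tau_\zeta$ is replaced by $\e^{\im k\cdot\zeta}\tau_\zeta$. By the Bloch decomposition, $L$ on $\cK$ is the direct integral of these operators. Hence resolvent bounds that hold for all media hold also on $\cK$.

Define $\cI:\cM\to\cH$, $\cJ:\cM^\Sigma\to\cH$ and $\nabla_k:\cM\to\cM^\Sigma$ by
$$\cI m(y)=\varrho(0,y)m,\quad \cJ b(y)=\sum_{\zeta\in\Sigma}h(\zeta)\varrho(\zeta,y)b(\zeta),\quad\nabla_km(\zeta)=\e^{\im k\cdot\zeta}\tau_\zeta m-m .$$
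One may think of $\cI m$ as a local equilibrium with profile $\tau_xm$, and of $\cJ$ as the current. Since $L\varrho=0$, any exponentially bounded function $b:\Z^d\to\cM$ satisfies
\begin{equation}\label{eq:leibniz}
L\big[\varrho(x,y)b(x)\big]=\sum_\zeta h(\zeta)\varrho(x+\zeta,y)\big[b(x+\zeta)-b(x)\big].
\end{equation}
In particular,
\begin{equation}\label{eq:LI}
\hL_k\cI=\cJ\nabla_k .
\end{equation}

The function $q(x,x')=\sum_y\varrho(x,y)^*\varrho(x',y)$ of $u$ is continuous, real and symmetric in $x,x'$. Since $\Omega$ is compact, $Z=\cI^*\cI=q(0,0)$ satisfies $c\le Z\le C$. Let $\Pi=\cI Z^{-1}\cI^*$ be the orthogonal projection onto $\ran\cI$. The relation $\tau_{-\zeta}\,q(0,\zeta)=q(0,-\zeta)\tau_{-\zeta}$ gives
\begin{equation}\label{eq:s}
\cI^*\cJ\nabla_k=\nabla_k^\dagger\,\mathbf s\,\nabla_k,\qquad\nabla_k^\dagger:=(\nabla_{\bar k})^*,
\end{equation}
where $\mathbf s$ is the bounded self-adjoint operator $\mathbf sb(\zeta)=-\frac12h(\zeta)q(0,\zeta)b(\zeta)$.

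\subsection{Complex translation}
For real $\vartheta$, let $\cT_\vartheta$ be the second quantization of $f\mapsto f(\cdot+\vartheta)$. Call $\Psi\in\cD$ \emph{regular} if $\cT_\vartheta\Psi$ extends to an analytic $\cD$-valued function on $|\Im\vartheta|<\theta_0$, and write $\Psi^\theta$ for its value at $\vartheta=\im\theta$. For regular vectors $\ip\Phi\Psi=\ip{\Phi^{-\theta}}{\Psi^\theta}$. By Assumption \ref{ass:g} and Lemma \ref{lem:dyson}, the rows of $\varrho$ and $\Xi$ are regular, and their translates are continuous in $u$. This defines $\cI^\theta$ and $\cJ^\theta$. We put
$$\cI^\dagger=(\cI^{-\theta})^*,\qquad\cJ^\dagger=(\cJ^{-\theta})^*,\qquad\Pi^\theta=\cI^\theta Z^{-1}\cI^\dagger .$$

Let $0<\theta\le\theta_0/2$. Obtain $\hL_k^\theta$ and $L^\theta$ from $\hL_k$ and $L$ by the replacements
$$B\to B+\im\theta N,\qquad\phi_\xi(f)\to a_\xi^*\big(f(\cdot+\im\theta)\big)+a_\xi\big(f(\cdot-\im\theta)\big).$$
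Our generator is
$$\cL_k=-\im\hL_k^\theta=-\im\hL_k+\theta N+E_\theta,\qquad\norm{E_\theta\psi}\le C\theta\norm\psi_+ .$$
It is a perturbation of the normal operator $-\im B+\theta N$ with relative bound zero. So $\cL_k$ and $\cL_k^*$ are closed on $D(B)\cap D(N)$, and $\cD$ is a core for both. There is $c_1$, independent of $\theta$, such that $\cL=\cL_0$ and its adjoint satisfy
\begin{equation}\label{eq:accretive}
\Re\ip\psi{\cL\psi}\ \ge\ \tfrac\theta2\norm\psi_+^2-c_1\theta\norm\psi^2 .
\end{equation}
Also $\norm{\cL_k-\cL}\le C|k|$ for $|k|\le1$. Thus $\e^{-t\cL_k}$ is a strongly continuous semigroup. The term $\theta N$ takes the place of the Markov generator of \cite{KS,MS}.

\begin{lem}\label{lem:FKP}
\begin{enumerate}
\item Let $\Phi,\Psi$ be regular and $\alpha\in\{0,1\}$. Then
\begin{equation}\label{eq:deform}
\ip\Phi{(-\im\hL+\alpha\Pi+\eta)^{-1}\Psi}=\ip{\Phi^{-\theta}}{(\cL+\alpha\Pi^\theta+\eta)^{-1}\Psi^\theta}
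\end{equation}
on any half plane $\Re\eta>s\ge0$ on which the right hand resolvent exists.
\item There are bounded maps $\cX_z:\cH\to\cM$, entire in $z$, such that
\begin{equation}\label{eq:FKP}
\sum_x\e^{\im z\cdot x}p_t(x)\,\tau_xm=\cX_z\,\e^{-t\cL_z}\cI^\theta m,\qquad m\in\cM,\ t\ge0 .
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
For regular $\Psi$, the Dyson series for $\cT_\vartheta\e^{\im t\hL_k}\Psi$ continues analytically term by term, and converges locally uniformly in the strip. So $\e^{\im t\hL_k}\Psi$ is regular and $(\e^{\im t\hL_k}\Psi)^\theta=\e^{-t\cL_k}\Psi^\theta$. Likewise $(\Pi\Psi)^\theta=\Pi^\theta\Psi^\theta$. Expanding in powers of the bounded operator $\alpha\Pi$, we obtain the analogue of eq.~\eqref{eq:deform} for the semigroups. A Laplace transform and analytic continuation in $\eta$ give (1).

The $z$-extension of $\cI m$ is $\sum_wP_w^L\varrho\,\e^{\im z\cdot w}\tau_wm$. By Lemma \ref{lem:algebra}, the left hand side of eq.~\eqref{eq:FKP} is therefore the pairing of $\Xi$ with the $z$-extension of $\e^{\im t\hL_z}\cI m$. This gives (2) with
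$$\cX_z\psi=\sum_{x,y}\e^{\im z\cdot x}\,\Xi^{-\theta}(x,y)^*\,T_x\psi(y-x).$$
The sum over $x$ is finite, since $U_R$ does not act on $x$.
\end{proof}

\section{Spectral theory of the generators}\label{sec:spectral}
By eq.~\eqref{eq:LI}, $\cI^\theta m$ is an approximate null vector of $\cL$ whenever $\nabla m$ is small. In a disordered medium there are many such $m$, so zero is not isolated in the spectrum. The next three lemmas show that these are the only slow modes, and that they relax at a rate of order $\norm{\nabla m}^2$.

A \emph{cocycle} is a map $b:\Z^d\to\cM$ with $b(x+y)=b(x)+\tau_xb(y)$. It is determined by its restriction to $\Sigma$, and $\norm{b(x)}\le C|x|\norm b$. We regard the cocycles as a closed subspace of $\cM^\Sigma$. This subspace contains $\ran\nabla$.

\begin{lem}[Liouville theorem]\label{lem:liouville}
Let $\chi\in D(\hL)$.
\begin{enumerate}
\item If $\hL\chi=\cJ b$ for a cocycle $b$, then $\chi=\cI m$ and $b=\nabla m$ for some $m\in\cM$.
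\item If $\hL\chi=E\chi$ with $E\ne0$, then $\chi=0$.
\end{enumerate}
\end{lem}

\begin{lem}[Uniform resolvent bounds]\label{lem:resolvent}
There is $\theta\in(0,\theta_0/2]$ such that, for all media, all $\eta$ with $\Re\eta\ge0$, and all $\delta>0$,
$$\norm{(\cL+\Pi^\theta+\eta)^{-1}}\le C,\qquad\text{and}\qquad\norm{(\cL+\eta)^{-1}}\le C_\delta\ \text{ if }|\eta|\ge\delta .$$
\end{lem}
Fix this $\theta$. By a Neumann series, the operators
$$G=G(k,\eta)=(\cL_k+\Pi^\theta+\eta)^{-1},\qquad\bA(k,\eta)=\cJ^\dagger G\cJ^\theta-\im\mathbf s$$
are bounded and analytic in a neighborhood of $(0,0)$, uniformly in the medium. Let $\bA_0=\bA(0,0)$.

\begin{lem}[Ellipticity]\label{lem:elliptic}
There is $c>0$ such that $\Re\ip b{\bA_0b}\ge c\norm b^2$ for every medium and every cocycle $b$.
\end{lem}

Lemma \ref{lem:liouville} is proved in Appendix \ref{sec:liouville}, and the other two in Appendix \ref{sec:uniform}. They allow us to reduce the resolvent of $\cL_k$ to the divergence form operator
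$$S=S(k,\eta)=\eta(1+\eta)Z+\nabla_k^\dagger\,\bA(k,\eta)\,\nabla_k\qquad\text{on }\cM .$$

\begin{lem}\label{lem:S}
There are $\eta_0>0$ and $C_0\ge1$ such that the following holds if $\Re\eta\ge0$ and $C_0|k|^2<|\eta|\le\eta_0$. For all $p\in\cM$,
\begin{equation}\label{eq:coercive}
|\ip p{Sp}|\ \ge\ c\big(|\eta|\norm p^2+\norm{\nabla p}^2\big).
\end{equation}
Furthermore,
\begin{equation}\label{eq:schur}
(\cL_k+\eta)^{-1}=G+\big(\cI^\theta+\im G\cJ^\theta\nabla_k\big)S^{-1}\big(\cI^\dagger+\im\nabla_k^\dagger\cJ^\dagger G\big).
\end{equation}
\end{lem}
\begin{proof}
The number $\eta\ip p{Zp}$ lies in the closed right half plane. By Lemma \ref{lem:elliptic}, $\ip{\nabla p}{\bA_0\nabla p}$ lies in a fixed sector $|\arg|\le\frac\pi2-c$. So the modulus of their sum is at least $c(|\eta|\norm p^2+\norm{\nabla p}^2)$. This sum differs from $\ip p{Sp}$ by at most
$$C\big[(|\eta|^2+|k|^2)\norm p^2+|k|\norm p\norm{\nabla p}+(|k|+|\eta|)\norm{\nabla p}^2\big].$$
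Taking $\eta_0$ small and $C_0$ large gives eq.~\eqref{eq:coercive}. In particular $S$ is invertible.

By analytic continuation of eq.~\eqref{eq:LI} and its adjoint, $\cL_k\cI^\theta=-\im\cJ^\theta\nabla_k$ and $\cI^\dagger\cL_k=-\im\nabla_k^\dagger\cJ^\dagger$. Also $\cI^\dagger\cI^\theta=Z$ and $\cI^\dagger\cJ^\theta=\cI^*\cJ$. Hence
$$(1+\eta)G\cI^\theta=\cI^\theta+\im G\cJ^\theta\nabla_k,\qquad(1+\eta)\cI^\dagger G=\cI^\dagger+\im\nabla_k^\dagger\cJ^\dagger G .$$
Together with eq.~\eqref{eq:s}, this gives $(1+\eta)^2(Z-\cI^\dagger G\cI^\theta)=S$. Since $\cL_k+\eta=G^{-1}-\cI^\theta Z^{-1}\cI^\dagger$, its inverse is
$$G+G\cI^\theta\big(Z-\cI^\dagger G\cI^\theta\big)^{-1}\cI^\dagger G,$$
which is eq.~\eqref{eq:schur}.
\end{proof}

It follows from eq.~\eqref{eq:coercive} that, in the same region and for $k'\in\{0,k\}$,
\begin{equation}\label{eq:Sbounds}
\norm{S^{-1}}\le C|\eta|^{-1},\qquad\norm{\nabla_{k'}S^{-1}}+\norm{S^{-1}\nabla_{k'}^\dagger}\le C|\eta|^{-1/2}.
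\end{equation}

\begin{lem}\label{lem:semigroup}
There is $k_0>0$ such that $\norm{\e^{-t\cL_k}}\le C\e^{C_0|k|^2t}$ for all $t\ge0$ and all $k\in\C^d$ with $|k|\le k_0$.
\end{lem}
\begin{proof}
Let $R(\eta)=(\cL_k+\eta)^{-1}$. We claim that
$$\norm{R(\eta)}\le C(1+|\eta|^{-1})\qquad\text{for }\Re\eta>C_0|k|^2 .$$
For $|\eta|\le\eta_0$ this follows from eqs.~\eqref{eq:schur} and \eqref{eq:Sbounds}. For $|\eta|\ge\eta_0$ and small $k_0$ it follows from Lemma \ref{lem:resolvent} and a Neumann series.

By eq.~\eqref{eq:accretive}, $\norm{\e^{-s\cL_k}}\le\e^{(a_1-1)s}$ for some constant $a_1$. So we may assume $t\ge1$. Put $a=C_0|k|^2+1/t$. The Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN} states that a semigroup on a Hilbert space decays exponentially if its generator has a bounded resolvent on the right half plane. It applies to $\e^{-s(\cL_k+a)}$, so by Plancherel's formula
$$\int_0^\infty\e^{-2as}\norm{\e^{-s\cL_k}\psi}^2\di s=\frac1{2\pi}\int\norm{R(a+\im E)\psi}^2\di E .$$
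The region $|E|\le1$ contributes at most $Ct\norm\psi^2$. For $|E|\ge1$ the resolvent identity gives $\norm{R(a+\im E)\psi}\le C\norm{R(a_1+\im E)\psi}$, so this region contributes at most $C\norm\psi^2$. The same bounds hold for the adjoint. Therefore
$$t\e^{-at}|\ip\varphi{\e^{-t\cL_k}\psi}|=\Big|\int_0^t\ip{\e^{-(t-s)(\cL_k^*+a)}\varphi}{\e^{-s(\cL_k+a)}\psi}\di s\Big|\le Ct\norm\varphi\norm\psi .\qedhere$$
\end{proof}

\section{Convergence of the characteristic function: proofs of Theorems \ref{thm:CF} and \ref{thm:green}}\label{sec:proof}
\subsection{Proof of Theorem \ref{thm:CF}}
Let $\cM=L^2(\mu)$. By eq.~\eqref{eq:FKP},
\begin{equation}\label{eq:M}
M_t(z)=\cX_z\e^{-t\cL_z}\cI^\theta1,\qquad\cX_0\cI^\theta1=\norm{\psi_0}^2 .
\end{equation}
By Lemma \ref{lem:semigroup}, the entire $L^2(\mu)$-valued functions $z\mapsto M_{t/\epsilon^2}(\epsilon z)$ are locally uniformly bounded as $\epsilon\to0$. By Vitali's theorem it suffices to prove convergence for each fixed $z\in\C^d$.

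We first define $\bD$. Let $b_z^0$ be the cocycle $b_z^0(x)=\im(z\cdot x)1$. It is orthogonal to $\ran\nabla$. By Lemma \ref{lem:elliptic} and the Lax--Milgram theorem, there is a unique
$$b_z\in b_z^0+\overline{\ran\nabla}\qquad\text{with}\qquad\nabla^*\bA_0b_z=0 .$$
It is linear in $z$, and $\norm{b_z}\le C|z|$. Define the symmetric matrix $\bD$ by
\begin{equation}\label{eq:D}
\Lambda:=\tfrac12z\cdot\bD z=\frac{\ip{b^0_{\bar z}}{\bA_0b_z}}{\ip1{Z1}} .
\end{equation}
For real $z$ the numerator equals $\ip{b_z}{\bA_0b_z}$. Its real part is at least $c\norm{b_z^0}^2\ge c|z|^2$. Hence $\Re\bD\ge c$ and $\norm\bD\le C$.

Fix $\nu>C_0|z|^2$ and let $S=S(\epsilon z,\epsilon^2\nu)$. We claim that
\begin{equation}\label{eq:homog}
(\nu+\Lambda)\,\epsilon^2S^{-1}Z1\ \xrightarrow[]{\epsilon\to0}\ 1\qquad\text{in }L^2(\mu).
\end{equation}
Given $\delta>0$, choose $m$ with $\norm{b_z^0+\nabla m-b_z}\le\delta$, and let $m_\epsilon=1+\epsilon m$. Then $\epsilon^{-1}\nabla_{\epsilon z}m_\epsilon\to b_z^0+\nabla m$. So
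$$\epsilon^{-2}Sm_\epsilon=\nu Z1+\epsilon^{-1}\nabla_{\epsilon z}^\dagger(\bA_0b_z+e_\epsilon)+o(1),\qquad\limsup_{\epsilon\to0}\norm{e_\epsilon}\le C\delta .$$
Since $\nabla^*\bA_0b_z=0$,
$$\epsilon^{-1}\nabla_{\epsilon z}^\dagger\bA_0b_z\ \to\ f:=-\im\sum_{\zeta\in\Sigma}(z\cdot\zeta)\,\tau_{-\zeta}(\bA_0b_z)(\zeta).$$
By eq.~\eqref{eq:D}, $f_0=f-\Lambda Z1$ has mean zero. By ergodicity $\ker\nabla$ consists of the constants, so $f_0\in\overline{\ran\nabla^*}$. Now eq.~\eqref{eq:Sbounds} shows that $\epsilon^2S^{-1}$ is bounded, that $\epsilon^2S^{-1}f_0\to0$, and that $\norm{\epsilon S^{-1}\nabla_{\epsilon z}^\dagger e_\epsilon}\le C\norm{e_\epsilon}$. Applying $\epsilon^2S^{-1}$ to the expression for $\epsilon^{-2}Sm_\epsilon$, we find
$$\limsup_{\epsilon\to0}\big\Vert m_\epsilon-(\nu+\Lambda)\epsilon^2S^{-1}Z1\big\Vert\le C\delta .$$
Since $m_\epsilon\to1$ and $\delta$ is arbitrary, eq.~\eqref{eq:homog} follows.

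Let $\varphi=\cI^\theta1$ and $\cL^\epsilon=\epsilon^{-2}\cL_{\epsilon z}$. By eqs.~\eqref{eq:schur}, \eqref{eq:Sbounds} and \eqref{eq:homog},
$$\varphi_\epsilon:=(\nu+\Lambda)(\cL^\epsilon+\nu)^{-1}\varphi=(\nu+\Lambda)\,\cI^\theta\epsilon^2S^{-1}Z1+O(\epsilon)\ \to\ \varphi .$$
Hence $(\cL^\epsilon-\Lambda)\varphi_\epsilon=(\nu+\Lambda)(\varphi-\varphi_\epsilon)\to0$. By Lemma \ref{lem:semigroup}, $\e^{-s\cL^\epsilon}$ is bounded uniformly for $s\le t$ and small $\epsilon$. Duhamel's formula then gives $\e^{-t\cL^\epsilon}\varphi\to\e^{-t\Lambda}\varphi$. By eq.~\eqref{eq:M},
$$M_{t/\epsilon^2}(\epsilon z)\ \to\ \norm{\psi_0}^2\e^{-t\Lambda}\qquad\text{in }L^2(\mu).$$
Finally, $M_t(-z)=\overline{M_t(z)}$ for real $z$, so $\bD$ is real.\qed

\subsection{Proof of Theorem \ref{thm:green}}
Fix $u\in\Omega$. Take the medium $\cM=\ell^2(\Z^d)$, with $\tau_\zeta m(w)=m(w+\zeta)$ and with $u_x$ acting as multiplication by $w\mapsto u_{w+x}$. Evaluating eq.~\eqref{eq:FKP} at $w=0$ gives
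$$p_t(x)=\ip{\delta_0}{\cX_0\e^{-t\cL}\cI^\theta\delta_x},\qquad\cX_0\cI^\theta=\sum_y|\psi_0(y)|^2\tau_y .$$
We may assume $\eta\le\eta_0$, since $p_t(x)\le\norm{\psi_0}^2$. Let $\norm f_*^2=\ip f{(\eta+\nabla^*\nabla)^{-1}f}$. Then $\norm{\nabla^*b}_*\le\norm b$, and eq.~\eqref{eq:coercive} gives $|\ip f{S^{-1}f'}|\le C\norm f_*\norm{f'}_*$. Since $Z$ is a bounded multiplication operator, eq.~\eqref{eq:schur} yields
$$\int_0^\infty\e^{-\eta t}p_t(x)\di t\le C\big(1+\norm{\delta_0}_*\big)^2 .$$
The symbol of $\nabla^*\nabla$ is at least $c|k|^2$ on $[-\pi,\pi]^d$, because $\Sigma$ generates $\Z^d$. This proves the theorem.\qed

\appendix
\numberwithin{lem}{section}
\setcounter{lem}{0}

\section{Two lemmas on radiation and the proof of Lemma \ref{lem:liouville}}\label{sec:liouville}
Fix a site $\xi$, and let $P=P_\xi$ and $Q=[K,P]$. Then $[L,P^L]=Q^L$ and $[L,P^R]=Q^R$. For a kernel $\Psi$ put
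$$\mathfrak n(\Psi)^2=\int\norm{a_\xi(\omega)\Psi}_{\cK}^2\di\omega .$$
If $\Psi$ is the extension of $\psi\in\cH$, then $\mathfrak n(\Psi)=\norm{N^{1/2}\psi}$ and $\norm{P^L\Psi}=\norm{P^R\Psi}=\norm\psi$. For a function $f$ on $\R$ we write $f_\beta(v)=\e^{\beta v/2}f(v)$.

The first lemma says that an almost stationary state with few bosons does not radiate.

\begin{lem}\label{lem:emission}
Let $\Psi_n$ be kernels with square summable rows and columns, over media that may depend on $n$. Let $r_n=(L-E_n)\Psi_n$ with $E_n\in\R$. Suppose that $\norm{P^L\Psi_n}$, $\norm{P^R\Psi_n}$ and $\mathfrak n(\Psi_n)$ are bounded, and that $\norm{P^Lr_n}$, $\norm{P^Rr_n}$ and $\mathfrak n(r_n)$ tend to zero. Then for every $f\in C_c^\infty(\R)$,
\begin{equation}\label{eq:dark}
\big\Vert f(L-E_n)Q^L\Psi_n-f_\beta(L-E_n)Q^R\Psi_n\big\Vert_{\cK}\ \to\ 0 .
\end{equation}
\end{lem}
\begin{proof}
We drop the index $n$ and write $L'=L-E$. The canonical commutation relations give the pull-through formula
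\begin{equation}\label{eq:pull}
(L'+\omega)a_\xi(\omega)\Psi=a_\xi(\omega)r-g(\omega)P^L\Psi+\tilde g(\omega)P^R\Psi
\end{equation}
for almost every $\omega$, at first in $\cD'$. The right hand side and $a_\xi(\omega)\Psi$ lie in $\cK$, and $\cD$ is a core for $L$. So the identity holds in $\cK$.

Suppose first that $f\in C_c^\infty(\R\setminus\{0\})$. Then $w(\omega)=f(-\omega)/g(\omega)$ is bounded by Assumption \ref{ass:g}. Let $\varphi_\epsilon(v)=\epsilon^{-1}\varphi(v/\epsilon)$, with $\varphi\in C_c^\infty$ and $\int\varphi=1$. Apply $w(\omega)\varphi_\epsilon(L'+\omega)$ to eq.~\eqref{eq:pull} and integrate over $\omega$. The last two terms give
$$-(f*\varphi_\epsilon)(L')P^L\Psi+(f_\beta*\varphi_\epsilon)(L')P^R\Psi .$$
For the other two terms, note that $\int\norm{\overline F(L'+\omega)\Phi}^2\di\omega=\norm F_{L^2}^2\norm\Phi^2$ by the spectral theorem. Hence, by the Cauchy--Schwarz inequality,
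$$\Big\Vert\int F(L'+\omega)\Phi(\omega)\di\omega\Big\Vert\le\norm F_{L^2}\norm{\Phi(\cdot)}_{L^2(\R;\cK)} .$$
We use this with $F(v)=v\varphi_\epsilon(v)$ and with $F=\varphi_\epsilon$. The result is
$$\norm{f(L')P^L\Psi-f_\beta(L')P^R\Psi}\le C_f\big[\epsilon\big(\norm{P^L\Psi}+\norm{P^R\Psi}\big)+\epsilon^{1/2}\mathfrak n(\Psi)+\epsilon^{-1/2}\mathfrak n(r)\big].$$
Letting $n\to\infty$ and then $\epsilon\to0$, we see that the left hand side tends to zero.

For general $f\in C_c^\infty(\R)$, the function $vf(v)$ is a uniform limit of functions in $C_c^\infty(\R\setminus\{0\})$ supported in a fixed compact set. So the same conclusion holds for $vf(v)$. Since $L'P^L\Psi=Q^L\Psi+P^Lr$, and likewise on the right, eq.~\eqref{eq:dark} follows.
\end{proof}

\begin{lem}\label{lem:number}
Let $E\in\R$ and $\chi\in D(\hL)$. If $\Phi=(\hL-E)\chi$ is regular, then $\norm\chi_+<\infty$.
\end{lem}
\begin{proof}
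In this proof $\theta\to0$. Let $\eta=(c_1+1)\theta$ and $R_\theta=(\cL+\im E+\eta)^{-1}$. By eq.~\eqref{eq:accretive},
\begin{equation}\label{eq:Rtheta}
\tfrac\theta2\norm{R_\theta\psi}_+^2\le\Re\ip\psi{R_\theta\psi},\qquad\psi\in\cH .
\end{equation}
So $\norm{\eta R_\theta\psi}_+\le C\norm\psi$. Regular vectors are dense, so by eq.~\eqref{eq:deform} $\eta R_\theta$ converges weakly to the projection onto $\ker(\hL-E)$. Hence $\norm\psi_+\le C\norm\psi$ on this kernel.

Now let $\psi_\theta=R_\theta\Phi^\theta$. By eq.~\eqref{eq:deform} and the spectral theorem,
$$\Re\ip{\Phi^{-\theta}}{\psi_\theta}=\Re\ip\Phi{(\eta-\im(\hL-E))^{-1}\Phi}\le\eta\norm\chi^2 .$$
Since $\norm{\Phi^\theta-\Phi^{-\theta}}=O(\theta)$, eq.~\eqref{eq:Rtheta} shows that $\norm{\psi_\theta}_+$ is bounded. A weak limit point $\psi$ satisfies $\norm\psi_+<\infty$ and $-\im(\hL-E)\psi=\Phi$. Thus $\chi+\im\psi\in\ker(\hL-E)$, and the lemma follows.
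\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:liouville}]
We treat both parts together, putting $E=0$ in part (1) and $b=0$ in part (2). Identify $\chi$ with its extension and let
$$\Psi(x,y)=\varrho(x,y)b(x)-\chi(x,y).$$
By eq.~\eqref{eq:leibniz} and the cocycle property, $(L-E)\Psi=0$. The rows and columns of $\Psi$ are square summable, and $\mathfrak n(\Psi)<\infty$ for every $\xi$. For $\chi$ this follows from Lemma \ref{lem:number}. For $\varrho b$ it follows from the description of $\varrho$ after Lemma \ref{lem:algebra}, since $b$ grows at most linearly.

Apply Lemma \ref{lem:emission} to the constant sequence $\Psi$. Pairing with vectors in $\cD$ and letting $f\uparrow1$, we obtain $Q^L\Psi=\e^{\beta(L-E)/2}Q^R\Psi$ in $\cD'$. Since $\Psi=\e^{-\beta(L-E)/2}\Psi$, Lemma \ref{lem:algebra} gives
$$Q^L\Psi=\e^{\beta L/2}Q^R\e^{-\beta L/2}\Psi=UQ^RU^{-1}\Psi .$$
As $Q^L$ commutes with $U$, the matrix $A=U^{-1}\Psi$ commutes with $[K,P_\xi]$ for every $\xi$. In terms of entries, for $x\ne\xi$ and $y\ne\xi$,
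\begin{align}
K(x,\xi)A(\xi,y)&=-A(x,\xi)K(\xi,y),\label{eq:c1}\\
(KA)(\xi,y)&=A(\xi,\xi)K(\xi,y).\label{eq:c2}
\end{align}
Choosing $x\in\xi+\Sigma$ in eq.~\eqref{eq:c1}, we see that $A(\xi,y)=K(\xi,y)c_\xi$ for $y\ne\xi$, with $c_\xi$ independent of $y$. Let $\zeta\in\Sigma$ have maximal Euclidean length. Then $2\zeta\notin\Sigma$, and $\zeta+\zeta$ is the only way to write $2\zeta$ as a sum of two elements of $\Sigma$. So eq.~\eqref{eq:c2} with $y=\xi+2\zeta$ reads $h(\zeta)^2c_{\xi+\zeta}=0$. Hence $A$ is diagonal. Now eq.~\eqref{eq:c2} gives $A(y,y)=A(\xi,\xi)$ for $y-\xi\in\Sigma$. Therefore $A(x,y)=-\delta_{x,y}\varphi$ for a single vector $\varphi$, which lies in a weighted version of $\cE$.

We have shown that
$$(U^{-1}\chi)(x,y)=\delta_{x,y}\big[b(x)\otimes\vac+\varphi\big].$$
The operator $U$ commutes with translations, so the left hand side is translation covariant, as $\chi$ is. Hence $b(x)\otimes\vac+\varphi=T_x\varphi$. The component of $\varphi$ orthogonal to the vacuum is thus invariant under all $T_x$. On such vectors $T_x\to0$ weakly as $|x|\to\infty$, since the weight does not involve the positions of the bosons. So $\varphi=m\otimes\vac$ for some $m\in\cM$. It follows that $b=\nabla m$ and $\chi=\cI m$. In part (2) we conclude that $E\chi=\hL\cI m=\cJ\nabla m=0$.
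\end{proof}

\section{Proofs of Lemmas \ref{lem:resolvent} and \ref{lem:elliptic}}\label{sec:uniform}
Fix a Lipschitz function $j:[0,\infty)\to[0,1]$ that vanishes on $[0,\frac12]$ and equals one on $[1,\infty)$. A cutoff $j(|\cdot|/\ell)$ in a position variable commutes with the generators up to an operator of norm $C/\ell$. We use Lemma \ref{lem:emission} with $\xi=0$.

\subsection{Decoherence far from the diagonal}
\begin{lem}\label{lem:far}
There are $\theta\in(0,\theta_0/2]$ and $\ell_0$ with the following property. For every medium, every $\eta$ with $\Re\eta\ge-\theta$, and every $\psi\in\cD$ that vanishes for $|y|\le\ell_0$,
$$\norm{(\cL+\eta)\psi}\ge\theta\norm\psi .$$
\end{lem}
\begin{proof}
Otherwise, for each large $n$ there is a counterexample $\psi_n,\eta_n$ with $\theta=1/n$, $\ell_0=n$ and $\norm{\psi_n}=1$. By eq.~\eqref{eq:accretive}, $\norm{\psi_n}_+\le C$ and $|\Re\eta_n|\le C/n$. With $E_n=\Im\eta_n$ it follows that $\norm{(\hL-E_n)\psi_n}_-\le C/n$. Let
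$$\psi_n'=\big[1-j(N/n^{2/3})\big]\psi_n .$$
Then $\norm{\psi'_n}\to1$. The fields change $N$ by one, so the commutator of $\hL$ with this cutoff, applied to $\psi_n$, has norm at most $Cn^{-2/3}$ and is supported on $N\le n^{2/3}+1$. Hence
$$\norm{(\hL-E_n)\psi_n'}_+\le Cn^{2/3}n^{-1}+Cn^{1/3}n^{-2/3}\ \to\ 0 .$$
So Lemma \ref{lem:emission} applies to the extensions $\Psi_n$ of $\psi'_n$.

The kernel $Q^L\Psi_n$ is supported on $|x|\le C$, and $Q^R\Psi_n$ on $|x|\ge n-C$. Multiply eq.~\eqref{eq:dark} by $1-j(2|x|/n)$. By the Fourier representation, this cutoff commutes with $f(L-E_n)$ and $f_\beta(L-E_n)$ up to $O(1/n)$. We find that $f(L-E_n)Q^L\Psi_n\to0$ for every $f\in C_c^\infty(\R)$.

On the other hand, $[L,Q^L]$ involves only the rows $|x|\le C$ and is bounded relative to $(N+1)^{1/2}$. So $\norm{(L-E_n)Q^L\Psi_n}\le C$. Choosing $f=1$ on larger and larger intervals, we conclude that $Q^L\Psi_n\to0$. But $K^LP^L\Psi_n$ and $P^LK^L\Psi_n$ have disjoint supports, so $\norm{Q^L\Psi_n}\ge\norm h_{\ell^2}\norm{\psi_n'}$. This is a contradiction.
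\end{proof}

\subsection{A compactness estimate}
Fix $\theta$ as in Lemma \ref{lem:far}, and write $\cH=\cM\otimes\cH_0$ with $\cH_0=\ell^2(\Z^d;\cF)$. Let $s_*$ be the infimum of all $s>0$ such that $(\cL+\eta)^{-1}$ exists and is bounded, uniformly in the medium and in $\Re\eta\ge s$. By eq.~\eqref{eq:accretive}, $s_*\le c_1\theta$.

We use an orthonormal basis of $\cH_0$ made of vectors supported at one site $y$, whose Fock components are occupation number states built from Hermite functions at single sites $\xi$. Each basis vector is regular. It is also of the form $\Psi^\theta$, and of the form $\Phi^{-\theta}$, with $\Psi$ and $\Phi$ regular.

\begin{lem}\label{lem:garding}
There is a projection $\sP$ onto finitely many basis vectors of $\cH_0$ such that
\begin{equation}\label{eq:garding}
\norm\psi\le C\norm{(\cL+\alpha\Pi^\theta+\eta)\psi}+C\norm{\sP\psi}
\end{equation}
for all media, all $\psi\in D(\cL)$, $\alpha\in\{0,1\}$ and $\Re\eta\ge s_*-\theta/2$. The same bound holds with the adjoint operator.
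\end{lem}
\begin{proof}
Let $\psi\in\cD$ be a unit vector, and suppose that $r=(\cL+\eta)\psi$ has norm at most $\delta\le\theta$. Let $\ell\ge10\ell_0$ be an integer. By eq.~\eqref{eq:accretive}, and by Lemma \ref{lem:far} applied to $j(2|y|/\ell)\psi$,
\begin{equation}\label{eq:tight}
\norm\psi_+\le C,\qquad\norm{1_{|y|\ge\ell/2}\,\psi}\le C(\delta+\ell^{-1}).
\end{equation}

To localize the bosons we use the pull-through formula for $L^\theta$. Identify $r$ with its extension, and let $\Psi$ be the extension of $\psi$. Then
\begin{gather*}
a_0(\omega)\Psi=R(\omega)a_0(\omega)r+v(\omega),\qquad R(\omega)=\big(-\im L^\theta+\eta+\theta-\im\omega\big)^{-1},\\
v(\omega)=\im R(\omega)\big[g(\omega+\im\theta)P_0^L\Psi-\tilde g(\omega+\im\theta)P_0^R\Psi\big].
\end{gather*}
Since $\Re(\eta+\theta)\ge s_*+\theta/2$, the resolvent $R(\omega)$ is uniformly bounded on $\cK$. By eq.~\eqref{eq:accretive} for the adjoint, $\norm{R(\omega)^*\Phi}_+\le C\norm\Phi$, and so $\norm{R(\omega)\Phi}\le C\norm\Phi_-$. As $\int\norm{a_0(\omega)r}_-^2\di\omega\le\delta^2$, we obtain
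$$\norm{a_0(\cdot)\Psi-v}_{L^2(\R;\cK)}\le C\delta .$$

The function $v$ has two useful properties. First, $\norm{v(\omega)}+\norm{v'(\omega)}\le C\e^{-|\omega|}$. Let $\pi_1$ be the projection of $L^2(\R)$ onto functions that are supported in $[-\ell,\ell]$ and constant on the intervals $[i/\ell,(i+1)/\ell)$, $i\in\Z$. Then $\norm{(1-\pi_1)v}_{L^2}\le C/\ell$. Second, $j(|x|/\ell)$ annihilates $P_0^L\Psi$ and commutes with $R(\omega)$ up to $C/\ell$. By eq.~\eqref{eq:tight}, $\norm{1_{|x|\ge\ell}\,v}_{L^2}\le C(\delta+\ell^{-1})$.

Now $a_0(\omega)\Psi(x,y)=T_xa_{-x}(\omega)\psi(y-x)$. So the finite rank projection $\pi=\pi_1\otimes1_{|\xi|<\ell}$ of the one boson space satisfies
$$\ip\psi{\mathrm d\Gamma(1-\pi)\psi}\le\norm{(1-\pi_1)a_0(\cdot)\Psi}_{L^2}^2+\norm{1_{|x|\ge\ell}\,a_0(\cdot)\Psi}_{L^2}^2\le C(\delta+\ell^{-1})^2 .$$
Let $\sP_0=1_{|y|<\ell}\,1_{N\le\ell}\,\Gamma(\pi)$, a finite rank projection on $\cH_0$. Since $1-\Gamma(\pi)\le\mathrm d\Gamma(1-\pi)$, we have
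$$\norm{(1-\sP_0)\psi}^2\le C(\delta+\ell^{-1})^2+C\ell^{-1}\le\tfrac14$$
for a suitable fixed choice of $\delta$ and $\ell$. Hence, for all $\psi\in D(\cL)$,
$$\norm\psi\le\delta^{-1}\norm{(\cL+\eta)\psi}+2\norm{\sP_0\psi}.$$
Because $h$ and $g$ are real, complex conjugation takes $\cL^*$ to the operator $\cL$ of the conjugate medium, and it preserves $\sP_0$. So the same bound holds for the adjoint.

Finally, let $\sP$ increase to the identity. Then $\norm{(1-\sP)\sP_0}\to0$. Also $\norm{(1-\sP)\cI^{\pm\theta}}\to0$ uniformly in the medium, because $u\mapsto\varrho^{\pm\theta}(0,\cdot)$ has compact range in $\cH_0$. For $\sP$ large enough we may therefore add $\alpha\Pi^\theta$, replace $\sP_0$ by $\sP$, and absorb the errors.
\end{proof}

We claim that
\begin{equation}\label{eq:linear}
\norm{(\cL+\alpha\Pi^\theta+\eta)^{-1}}\le C\big(1+(\Re\eta)^{-1}\big),\qquad\Re\eta>0 .
\end{equation}
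Let $s_0=\max(0,s_*-\theta/2)$. Suppose that the resolvent $R$ in question exists on a half plane $\Re\eta>s\ge s_0$. Using Lemma \ref{lem:garding} twice,
$$\norm R\le C+C\norm{R^*\sP}\le C+C\norm{\sP R\sP}.$$
By eq.~\eqref{eq:deform} and the choice of basis, $\norm{\sP R\sP}\le C/\Re\eta$, since $-\im\hL+\alpha\Pi$ is maximally accretive. So the bound in eq.~\eqref{eq:linear} holds on this half plane. If $s>s_0$, a Neumann series extends the resolvent to a larger half plane. Thus the bound holds for all $\Re\eta>s_0$. With $\alpha=0$ this gives $s_*\le s_0$. Hence $s_*=s_0=0$, which proves eq.~\eqref{eq:linear}.

\subsection{Limits of media}
Let $\cM_n$ be a sequence of media, and fix a free ultrafilter on $\mathbb N$, along which all limits of numbers are taken. The Hilbert space ultraproduct $\cM$ consists of the classes $[m_n]$ of bounded sequences, with $\ip{[m_n]}{[m'_n]}=\lim\ip{m_n}{m_n'}$. The operators $\tau_\zeta$ and $u_x$ act term by term.

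A bounded sequence $\psi_n\in\cM_n\otimes\cH_0$ has a \emph{limit} $\psi\in\cM\otimes\cH_0$, defined by
$$e^*\psi=[e^*\psi_n],\qquad e\in\cH_0,$$
where $e^*$ is the partial inner product. Note that $\norm{\sP\psi}=\lim\norm{\sP\psi_n}$. A continuous function $f:\Omega\to\cH_0$ is a uniform limit of polynomials in finitely many $u_x$. Hence $f^*\psi=[f^*\psi_n]$, and the limit of $fm_n$ is $f[m_n]$. So limits commute with $\cI^\theta,\cJ^\theta,\cI^\dagger,\cJ^\dagger,\Pi^\theta$ and $\mathbf s$.

For $e\in\cD\cap\cH_0$, the operator $e^*\cL$ is a finite sum of terms $\tau_\zeta f^*$. The vectors $m\otimes e$ span a core for $\cL^*$. Therefore, if $\cL\psi_n$ is bounded, then $\psi\in D(\cL)$ and $\cL\psi$ is the limit of $\cL\psi_n$. In each application we replace $\cM$ by the smallest closed subspace that is invariant under $\tau$ and the $u_x$ and contains the countably many vectors involved. This subspace is separable, so it is a medium.

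\begin{proof}[Proof of Lemma \ref{lem:resolvent}]
It suffices to prove the bounds for $\Re\eta>0$. Suppose that one of them fails. By eq.~\eqref{eq:linear}, there are media $\cM_n$, unit vectors $\psi_n$ and numbers $\eta_n$ with $\Re\eta_n\downarrow0$ such that
$$(\cL+\alpha\Pi^\theta+\eta_n)\psi_n\to0 .$$
Here either $\alpha=1$, or $\alpha=0$ and $|\eta_n|\ge\delta$. By Lemma \ref{lem:garding}, $\norm{\sP\psi_n}\ge c$ for large $n$. Since $\sP\cL$ is uniformly bounded, so is $\eta_n$. Let $\im E=\lim\eta_n$. The limit $\psi$ of the $\psi_n$ is non-zero and satisfies $(\cL+\alpha\Pi^\theta+\im E)\psi=0$.

In the limit medium, consider
$$X_\epsilon=\epsilon\,(\cL+\alpha\Pi^\theta+\im E+\epsilon)^{-1},\qquad0<\epsilon\le1 .$$
These operators are uniformly bounded by eq.~\eqref{eq:linear}, and $X_\epsilon\psi=\psi$. By the mean ergodic theorem, $\epsilon(-\im(\hL-E)+\alpha\Pi+\epsilon)^{-1}$ converges strongly to the projection onto the kernel of $-\im(\hL-E)+\alpha\Pi$. If this kernel were trivial, eq.~\eqref{eq:deform} would give $X_\epsilon\to0$ weakly, which is false.

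So the kernel contains a vector $\chi\ne0$. Pairing with $\chi$ and taking the real part gives $\alpha\Pi\chi=0$, and then $\hL\chi=E\chi$. By Lemma \ref{lem:liouville}, $E=0$ and $\chi\in\ran\cI$. If $\alpha=1$, this contradicts $\Pi\chi=0$. If $\alpha=0$, it contradicts $|E|\ge\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:elliptic}]
Let $b$ be a cocycle and let $\eta>0$ be small. Put $\chi_\eta=(-\im\hL+\Pi+\eta)^{-1}\cJ b$. By eq.~\eqref{eq:deform},
\begin{equation}\label{eq:flux}
\Re\ip b{\bA(0,\eta)b}=\Re\ip{\cJ b}{\chi_\eta}=\norm{\Pi\chi_\eta}^2+\eta\norm{\chi_\eta}^2 .
\end{equation}
Hence $\Re\ip b{\bA_0b}\ge0$. Suppose that equality holds. Since $\bA(0,\eta)$ is analytic at $\eta=0$, the left hand side of eq.~\eqref{eq:flux} is $O(\eta)$. So $\chi_\eta$ is bounded and $\Pi\chi_\eta\to0$. A weak limit point $\chi$ satisfies $\Pi\chi=0$ and $-\im\hL\chi=\cJ b$. By Lemma \ref{lem:liouville}, $-\im\chi=\cI m$ and $b=\nabla m$. Since $\Pi\chi=0$, we get $m=0$ and $b=0$. Thus $\Re\ip b{\bA_0b}>0$ for every non-zero cocycle in every medium.

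If there were no uniform lower bound, there would be unit cocycles $b_n$ in media $\cM_n$ with $\Re\ip{b_n}{\bA_0b_n}\to0$. Then $b(x)=[b_n(x)]$ is a unit cocycle in the limit medium. By Lemma \ref{lem:resolvent} the vectors $G(0,0)\cJ^\theta b_n$ are bounded. Their limit $\psi$ solves $(\cL+\Pi^\theta)\psi=\cJ^\theta b$, so $\psi=G(0,0)\cJ^\theta b$. Hence $\bA_0b=[\bA_0b_n]$ and $\Re\ip b{\bA_0b}=0$, a contradiction.
\end{proof}

\section{Proof of Lemma \ref{lem:dyson}}\label{sec:dyson}
Let $s$ range over a bounded set. Terms of the first kind commute with $Y_0$ and are bounded in each norm $\norm\cdot_{(\kappa)}$. Conjugation by $\e^{sY_0}$ and by the weight multiplies the test function of a term of the second kind by an exponentially bounded function of $\omega$, so the test function stays bounded in $L^2$. Thus, in the norm $\norm\cdot_{(\kappa)}$, $I(s)$ is a finite sum of operators that change $N$ by $0$ or $\pm1$ and are bounded by $C_\kappa(N+1)^{1/2}$. Since $(N+1)\cdots(N+n)\le2^{N+n}n!$, we have
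$$\norm{I(s_1)\cdots I(s_n)\Psi}_{(\kappa)}\le C_\kappa^n\sqrt{n!}\,\norm{2^{N/2}\Psi}_{(\kappa)}\le C_\kappa^n\sqrt{n!}\,\norm\Psi_{(\kappa+1)} .$$
The simplex has volume $1/n!$, which gives the bound on $U_n$.

The operators $\e^{sY_0}$ are continuous on $\cD$ and entire in $s$. Hence so is $X(s)=\sum_nU_n(s)\e^{sY_0}$, and $X'(s)=X(s)Y$. The Taylor series of $X(s)\Psi$ is therefore $\sum_ns^nY^n\Psi/n!$, and the group property follows. In particular $\cD$ consists of entire vectors for $Y$. The last statement follows from Nelson's analytic vector theorem.\qed

\end{document}
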